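\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[textwidth=440pt,textheight=650pt]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cig}{Cig}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quasi-isometries of planar percolation clusters]{Independent percolation clusters in the plane are not quasi-isometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
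A quasi-isometry preserves distances up to bounded multiplicative and additive errors. Ab\'ert asked whether the infinite clusters of two independent percolations on a Cayley graph are quasi-isometric. For random subsets of the line the corresponding question has a positive answer. We show that for the square lattice the answer is negative: for every $1/2<p<1$, the infinite clusters of two independent bond percolations on $\Z^2$, with their graph metrics, are almost surely not quasi-isometric. The proof compares two thresholds. We construct a family of rare patterns such that one cluster contains a member of the family much closer to the origin than the other cluster contains any distorted copy of that member.
\end{abstract}

\maketitle

\section{Introduction}
Quasi-isometry is the basic equivalence of large-scale geometry. It ignores bounded detail and bounded stretching, and so it assigns a single geometry to all Cayley graphs of a finitely generated group. It is natural to ask whether a random construction also has a single geometry in this sense, that is, whether two independent samples are quasi-isometric.

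Ab\'ert asked this for the infinite clusters of bond percolation on a Cayley graph, see Peled \cite{Peled} for the history. The question proved difficult, and attention moved to a variant, proposed by Szegedy and by Benjamini, in which connectivity is ignored and a random subset carries the metric of the ambient space. Peled obtained quantitative results for this variant on the line, and Basu and Sly then settled it there.

\begin{theorem}[Basu and Sly \cite{BasuSly}]\label{thm:BS}
Two independent Poisson processes of unit intensity on $\R$ are almost surely quasi-isometric.
\end{theorem}

Basu, Sidoravicius and Sly announced the same statement for the plane in \cite{BSS1} and constructed Lipschitz embeddings of random fields in \cite{BSS2}. In the other direction, Li, Yu and Zheng \cite{LYZ} recently showed that independent Bernoulli subsets of a product of two regular trees are not quasi-isometric, using the rigidity of higher rank spaces. These results all concern the ambient metric. For the clusters themselves, with their own graph metric, we know of no earlier answer on any $\Z^d$ with $d\geq2$.

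Here we answer Ab\'ert's question for $\Z^2$, throughout the supercritical phase. In contrast to Theorem~\ref{thm:BS}, two independent clusters are almost surely \emph{not} quasi-isometric, even though they contain exactly the same finite patterns.

The starting point is the method by which Troscheit \cite{Troscheit} found the thresholds of the generalised Assouad spectrum of random sets. He weighs the probability of an extreme local configuration against the number of independent places where it could appear, and the Borel--Cantelli lemmas then locate the scale at which it starts to be seen. We apply this twice, to a family of patterns in one cluster and to the possible images of a single pattern in the other. A quasi-isometry changes the distance to a base point by a bounded factor, so it cannot exist if the two thresholds are far apart.

The difficulty is to separate the thresholds. A rare pattern can usually be shrunk by a constant factor, which makes it far more likely, and this is what makes Theorem~\ref{thm:BS} possible. We use planarity to build patterns that cannot be shrunk. The remaining tools are winding numbers and the Ornstein--Zernike asymptotics of Campanino and Ioffe \cite{CI}.

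\section{Definitions and Results}
All graphs are connected and locally finite. We identify a graph $G$ with its vertex set and write $d_G$ for the path metric. Subgraphs of $\Z^2$ need not be induced, and $|\cdot|$ is the Euclidean norm. For $K\geq2$, a map $f\colon G\to G'$ is a \emph{$K$-embedding} if
\[
K^{-1}d_G(x,y)-K\leq d_{G'}(f(x),f(y))\leq K\,d_G(x,y)\qquad\text{for all }x,y\in G.
\]
It is a \emph{$K$-quasi-isometry} if, in addition, every vertex of $G'$ is within distance $K$ of $f(G)$. Two graphs are quasi-isometric in the usual sense exactly when, for some integer $K$, there are $K$-quasi-isometries in both directions. The composition of a $K$-embedding and a $\lambda$-embedding is a $K\lambda$-embedding.

\subsection{Percolation clusters}
Declare each edge of $\Z^2$ open with probability $p$ and closed otherwise, independently, and write $\Prob_p$ for the law. For $p>1/2$ the open edges almost surely form a unique infinite component, the \emph{infinite cluster}. We refer to \cite{Grimmett} for background.

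\begin{theorem}\label{thm:main}
Let $p,p'\in(1/2,1)$, possibly equal. Let $\cC$ and $\cC'$ be the infinite clusters of independent bond percolations on $\Z^2$ with parameters $p$ and $p'$. Then, almost surely, $(\cC,d_{\cC})$ and $(\cC',d_{\cC'})$ are not quasi-isometric.
\end{theorem}

Taking $p=p'$ shows that every quasi-isometry class is a null set.

\begin{corollary}
Let $p\in(1/2,1)$ and let $X$ be any fixed metric space. Almost surely, the infinite cluster is not quasi-isometric to $X$.
\end{corollary}

\subsection{Incompressible animals}
An \emph{animal} is a finite connected subgraph of $\Z^2$. We call an animal $D$ \emph{$(\lambda,n)$-incompressible} if every animal into which $D$ has a $\lambda$-embedding has $\ell^1$-diameter at least $n$. In particular $D$ itself has $\ell^1$-diameter at least $n$. Composing embeddings gives the following observation.
\begin{equation}\label{eq:inherit}
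\begin{gathered}
\text{If $D$ is $(K\lambda,n)$-incompressible and has a $K$-embedding into an animal $D'$,}\\
\text{then $D'$ is $(\lambda,n)$-incompressible.}
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:core}
For every $\lambda\geq2$ and all sufficiently large $n$, the square $[-7n,7n]^2$ contains a $(\lambda,n)$-incompressible animal.
\end{theorem}

What matters is that the size of the square does not depend on $\lambda$. The example is a coarse version of the nested triangles graph of Dolev, Leighton and Trickey \cite{DLT}. As with the fat minors of Georgakopoulos and Papasoglu \cite{GP}, its parts are kept far apart so that their images remain disjoint.

We prove Theorem~\ref{thm:core} in Section~\ref{sect:planar} and Theorem~\ref{thm:main} in Section~\ref{sect:perc}. In outline, we surround an incompressible animal by a number of rings proportional to $n$. Each ring is a chain of closed dual paths separated by narrow open gates. A quasi-isometry sends such a ring to a similar ring around the image of the animal. Since the animal cannot keep shrinking, almost nothing is saved on the total length of the rings. The lengths of the individual dual paths can be chosen on many different scales, and the image has to respect these choices. The number of choices outweighs the bounded saving that is available at each gate.

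\begin{remark}
Planarity is essential to the proof, since it forces the images of the rings to surround the image of the animal and to be disjoint. We do not know whether Theorem~\ref{thm:main} holds on $\Z^d$ for $d\geq3$.
\end{remark}

\section{Proofs for planar graphs}\label{sect:planar}
We identify the vertices of the dual lattice with the unit squares of $\Z^2$, or with their centres. A square \emph{touches} a set of vertices if one of its corners belongs to the set. For a closed walk $\gamma$ in $\Z^2$, let $w_\gamma$ be its winding number modulo $2$. It vanishes outside the convex hull of $\gamma$. Its values on two adjacent squares differ exactly when $\gamma$ uses their common edge an odd number of times.

\subsection{Ladders}
Fix $K\geq2$, $r\geq1$, a graph $G$, and vertices $u,v\in G$. Two subsets of $G$ are \emph{far} from each other if their distance in $G$ exceeds
\[
\Lambda=10rK^4.
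\]
A \emph{ladder} consists of $m\geq3$ vertices $x_i$, $i\in\Z/m\Z$, called \emph{gates}, and of the following walks: a \emph{rung} $\rho_i$ from a vertex $x_i^-$ through $x_i$ to a vertex $x_i^+$, an \emph{inner rail} $\alpha_i$ from $x_i^-$ to $x_{i+1}^-$, and an \emph{outer rail} $\beta_i$ from $x_i^+$ to $x_{i+1}^+$. The inner and outer rails form closed walks $\alpha$ and $\beta$. The \emph{cell} $\gamma_i$ is the closed walk formed by $\rho_i$, $\beta_i$, $\rho_{i+1}$ and $\alpha_i$.

A finite family of ladders is \emph{admissible} if each of its ladders has the following properties.
\begin{enumerate}[(L1)]
\item There is a finite set $I\subset G$ that contains every $x_i^-$ and no $x_i^+$, such that each edge with exactly one end in $I$ has both ends within distance $r$ of one of the gates $x_i$.
\item Each gate $x_i$ is far from $\alpha$, from $\beta$, and from $\rho_l$ for $l\neq i$.
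\item For each $i$, the vertex $u$ and all gates of the family other than $x_i$ and $x_{i+1}$ can be joined to $v$ by walks far from $\gamma_i$.
\item The gate $x_1$ can be joined to $v$ by a walk far from $\alpha$, and to $u$ by a walk far from $\beta$.
\end{enumerate}
Different ladders are understood to have no gate in common.

Let $G'$ be a subgraph of $\Z^2$ and $f\colon G\to G'$ a $K$-quasi-isometry. For each unoriented edge $xy$ of $G$, fix a path of length at most $K$ in $G'$ between $f(x)$ and $f(y)$. Every walk $\gamma$ then has an image walk $f\gamma$. Put
\[
F=K(r+4K^2+1),\qquad S(X)=\{z\in G' : d_{G'}(z,f(X))\leq F\}.
\]
If $X$ is connected, then $S(X)$ is connected and contains the image of every walk in $X$. Since $\Lambda/K-K\geq2F$, the sets $S(X)$ and $S(Y)$ are disjoint whenever $X$ is far from $Y$. Hence
\begin{equation}\label{eq:const}
\begin{gathered}
\text{if $X$ is connected and far from a closed walk $\gamma$,}\\
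\text{then $w_{f\gamma}$ is constant on the squares touching $S(X)$.}
\end{gathered}
\end{equation}
Call an edge of $\Z^2$ \emph{absent} if it has an end in $G'$ but is not an edge of $G'$.

\begin{lemma}\label{lem:ladder}
Suppose $G$ has an admissible family of ladders. Then the following hold.
\begin{enumerate}[(a)]
\item For each cell $\gamma_i$ there is a dual path $\pi_i$, possibly a single square, that crosses only absent edges and joins a square touching $S(x_i)$ to a square touching $S(x_{i+1})$. The paths of different cells of the family are disjoint.
\item If $X$ is connected, contains $u$, and is far from all cells, then none of these paths touches $S(X)$.
\item For each ladder, $w_{f\beta}(f(u))\neq w_{f\beta}(f(v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\bar f\colon G'\to G$ with $d_{G'}(f\bar f(z),z)\leq K$ for all $z$. Then $\bar f$ sends adjacent vertices to vertices at distance at most $4K^2$, and $d_G(\bar ff(x),x)\leq2K^2$ for all $x$. Fix a ladder and let $I'=\bar f^{-1}(I)$, which is finite. An edge of $G'$ with exactly one end in $I'$ will be called a \emph{leak}.

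If $zz'$ is a leak, a geodesic from $\bar f(z)$ to $\bar f(z')$ contains an edge with exactly one end in $I$. By (L1), both $\bar f(z)$ and $\bar f(z')$ are within $r+4K^2$ of some gate $x_i$, and so the leak lies in $S(x_i)$. By (L2) the sets $S(x_i)$ are disjoint, the images of the rails contain no leaks, and all leaks on $f\rho_i$ lie in $S(x_i)$. Since $x_i^\pm$ are far from the gates, we also have $f(x_i^-)\in I'$ and $f(x_i^+)\notin I'$. Thus $f\rho_i$ traverses leaks an odd number of times. It follows that
\begin{equation}\label{eq:odd}
\text{an odd number of leaks in $S(x_i)$ are used an odd number of times by $f\gamma_i$.}
\end{equation}

Let $W_i$ be the set of squares on which $w_{f\gamma_i}$ differs from $w_{f\gamma_i}(f(v))$. A dual path that crosses only absent edges cannot enter or leave $W_i$. By (L3) and \eqref{eq:const},
\begin{equation}\label{eq:avoid}
\text{no square of $W_i$ touches $S(x)$ for a gate $x\neq x_i,x_{i+1}$ of the family.}
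\end{equation}

Let $\Sigma$ be the finite set of edges of $\Z^2$ with exactly one end in $I'$. Each edge of $\Sigma$ is a leak or is absent, and every square has an even number of sides in $\Sigma$. Join two squares when they share an absent edge of $\Sigma$. Then $W_i$ is a union of components of the resulting graph. Consider the pairs consisting of a square in $W_i$ and a leak that is one of its sides. Summing the number of sides in $\Sigma$ over a component shows that each component carries an even number of pairs. By \eqref{eq:avoid}, the leak in any pair lies in $S(x_i)$ or in $S(x_{i+1})$. A leak belongs to exactly one pair if $f\gamma_i$ uses it an odd number of times, and to zero or two pairs otherwise. By \eqref{eq:odd}, some component therefore carries an odd number of pairs with leak in $S(x_i)$. It must also carry a pair with leak in $S(x_{i+1})$. This component contains the required path $\pi_i\subset W_i$.

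Any other cell of the family has a gate different from $x_i$ and $x_{i+1}$. By \eqref{eq:avoid} one end of its path lies outside $W_i$, and so the whole path does. This proves (a). For (b), property (L3) and \eqref{eq:const} show that no square touching $S(X)$ lies in $W_i$.

For (c), let $\phi$ be the end of $\pi_1$ that touches $S(x_1)$. We have seen that $\phi\in W_1$ and that $\phi\notin W_i$ for $i\neq1$. Each rung belongs to two cells, so $\sum_iw_{f\gamma_i}=w_{f\alpha}+w_{f\beta}$. This function therefore takes different values at $\phi$ and at $f(v)$. By (L4) and \eqref{eq:const} we have $w_{f\alpha}(\phi)=w_{f\alpha}(f(v))$ and $w_{f\beta}(\phi)=w_{f\beta}(f(u))$, which gives (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}: nested squares}
For $0\leq j\leq2n+1$, let $Q_j$ be the boundary circuit of $[-n-2j,n+2j]^2$. Put $b=\lfloor n/6\rfloor$. For $s\in\{-4b,0,4b\}$ and $j\leq2n$, join $Q_j$ to $Q_{j+1}$ by the \emph{connector}
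\[
(s,n+2j)\to(s,n+2j+1)\to(s+b,n+2j+1)\to(s+b,n+2j+2).
\]
Let $D\subset[-7n,7n]^2$ be the union of the circuits and connectors. Call the two ends and a middle vertex of each connector \emph{nodes}. The nodes cut $D$ into paths of length at least $b/2$. Take $K=\lambda$ and $r=1$, and let $n$ be so large that $b/2>\Lambda$. Then any two disjoint unions of nodes and such paths are far from each other.

Choose nodes $u\in Q_0$ and $v\in Q_{2n+1}$. For $1\leq j\leq n$, form a ladder with $\alpha=Q_{2j-1}$ and $\beta=Q_{2j}$. Its rungs are the three connectors between these circuits, and its gates are their middle nodes. Property (L1) holds with $I$ the component of $u$ after the three gates are removed, and (L2) is clear. For each $s$, the connectors starting at abscissa $s$ and the segments $[s,s+b]\times\{n+2j\}$ form a path from $Q_0$ to $Q_{2n+1}$, which we call a column. The two halves of the column through $x_1$ give (L4). A cell is disjoint from the column through the third gate of its ladder. It is also disjoint from $Q_0$, from $Q_{2n+1}$ and from the other ladders, all of which meet that column. This gives (L3).

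Now let $f$ be a $\lambda$-embedding of $D$ into an animal. Choose image paths for the edges of $D$ and let $G'$ be their union. Then $f\colon D\to G'$ is a $\lambda$-quasi-isometry. By Lemma~\ref{lem:ladder}(c), every lattice path from $f(u)$ to $f(v)$ meets each of the $n$ pairwise disjoint walks $fQ_{2j}$. Hence $\|f(u)-f(v)\|_1\geq n$. \qed

\section{Percolation proofs}\label{sect:perc}
Fix $p,p'\in(1/2,1)$ and an integer $K\geq2$. The letters $c$ and $C$ denote positive constants that depend only on $p,p',K$ and may change from line to line. Constants that may also depend on the parameter $g$ introduced below are written $C_g$. None of them depends on $\lambda$ or $n$. All constants and parameters are chosen so that the statements also hold with $p$ and $p'$ interchanged. We use the Harris and BK inequalities, see \cite[Chapter~2]{Grimmett}.

\subsection{Estimates for connections}
A dual edge is \emph{closed} if the edge it crosses is closed. The closed dual edges form a subcritical percolation. Let $\tau(z)$ be the probability that two dual vertices differing by $z\in\Z^2$ are joined by a closed dual path.

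\begin{theorem}[Campanino and Ioffe {\cite[Theorems A and B]{CI}}]\label{thm:OZ}
There is a norm $\xi=\xi_p$ on $\R^2$ such that
\[
c\,(1+|z|)^{-1/2}e^{-\xi(z)}\leq\tau(z)\leq C(1+|z|)^{-1/2}e^{-\xi(z)}\qquad(z\in\Z^2).
\]
It is the support function of a convex body whose boundary is analytic and has positive curvature.
\end{theorem}

For a unit vector $\theta$ put $t_\theta=\nabla\xi(\theta)$, so that $t_\theta\cdot\theta=\xi(\theta)$. The statement about curvature gives
\begin{equation}\label{eq:curv}
c\,|z|\,\angle(z,\theta)^2\leq\xi(z)-t_\theta\cdot z\leq C|z|\,\angle(z,\theta)^2,
\end{equation}
where $\angle(z,\theta)\in[0,\pi]$ is the angle between the two vectors. Consequently
\begin{equation}\label{eq:linear}
\sum_{|z|\leq L}\tau(z)e^{t_\theta\cdot z}\leq CL\qquad(L\geq1),
\end{equation}
because for $j\geq1$ the annulus $j\leq|z|<j+1$ contributes at most $Cj^{-1/2}\sum_{i\geq0}e^{-ci^2/j}\leq C$.

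For a bounded set $X\subset\R^2$, let $T_p(X)$ be the perimeter of its convex hull, measured in the norm $\xi_p$. By Cauchy's formula, $T_p(X)$ is an integral of the widths of $X$. Hence $T_p$ is monotone, it grows by at most $C\varrho$ on passing to the $\varrho$-neighbourhood, and a closed polygon with vertex set $X$ has $\xi_p$-length at least $T_p(X)$.

\begin{theorem}[Antal and Pisztora {\cite[Theorem 1.1]{AP}}]\label{thm:AP}
The probability that $x,y\in\Z^2$ are joined by an open path, but by none of length at most $C|x-y|$, is at most $Ce^{-c|x-y|}$.
\end{theorem}

We also need to confine connections to the cigars
\[
\Cig_a(x,y)=\left\{z : \dist(z,[x,y])\leq a+\tfrac1{100}\min\{|z-x|,|z-y|\}\right\}.
\]

\begin{lemma}\label{lem:cigar}
There is an integer $r_0\geq2$ such that the following hold.
\begin{enumerate}[(a)]
\item With probability at least $\tau(y-x)/2$, two distinct dual vertices $x,y$ are joined by a closed dual path with vertices in $\Cig_{r_0}(x,y)$.
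\item With probability at least $c$, two vertices $x,y\in\Z^2$ are joined by an open path of length at most $C|x-y|$ with vertices in $\Cig_2(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z\notin\Cig_{r_0}(x,y)$ and, by symmetry, assume $a=|z-x|\leq|z-y|$. Then $a>r_0$ and $|z-y|\geq|x-y|/2$. The angle between $z-x$ and $y-x$ is at least $1/100$. Applying \eqref{eq:curv} in the direction of $y-x$ gives $\xi(z-x)+\xi(y-z)\geq\xi(y-x)+ca$. By the BK inequality and Theorem~\ref{thm:OZ}, a closed self-avoiding dual path from $x$ to $y$ passes through $z$ with probability at most
\[
\tau(z-x)\tau(y-z)\leq Ce^{-ca}\tau(y-x).
\]
The sum over $z$ is at most $\tau(y-x)/2$ if $r_0$ is large.

(b) With probability at least $1-Ce^{-ca}$, an $a\times4a$ rectangle has at least $ca$ edge-disjoint open crossings in the long direction, see \cite[Lemma 11.22]{Grimmett} and its proof. One of them has length at most $Ca$. With four such rectangles we obtain an open circuit of length at most $Ca$ in a square annulus of radii $a$ and $2a$, surrounding the inner square.

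Let $M$ be a large constant. Open all edges that lie within distance $2$ of $[x,y]$ and within distance $2M$ of $x$ or $y$. This has probability at least $c$, and it suffices when $|x-y|\leq3M$. Otherwise choose lattice points $z_j$ along $[x,y]$, from distance about $M$ from $x$ to distance about $M$ from $y$, such that
\[
1.4a_j\leq\|z_{j+1}-z_j\|_\infty\leq1.6a_j,\qquad a_j=\left\lfloor\tfrac1{1000}\min\{|z_j-x|,|z_j-y|\}\right\rfloor.
\]
The $a_j$ grow geometrically from both ends. So, for large $M$, with probability at least $1/2$ every annulus with centre $z_j$ and radii $a_j$, $2a_j$ contains a circuit as above. Consecutive circuits meet, since their interiors overlap and they cannot be nested. The circuits lie in the cigar, have total length at most $C|x-y|$, and meet the edges opened near $x$ and $y$. The Harris inequality completes the proof.
\end{proof}

\subsection{A family of rare patterns}\label{sect:patterns}
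Set
\[
r=200r_0,\qquad\Lambda=10rK^4,\qquad R=10\Lambda,\qquad\ell_0=10R.
\]
An integer $g\geq8\ell_0$ and a number $\eta\in(0,1)$, both depending only on $p,p',K$, will be fixed in Lemma~\ref{lem:sum}. Let $\lambda\geq2$. We always assume that $n$ is large in terms of all these parameters, and we put
\[
k=\lfloor\eta n\rfloor,\qquad N=n^3.
\]

For an animal $D$, let $\partial D$ be the set of edges of $\Z^2$ that have an end in $D$ but are not edges of $D$. Let $\mu_p(D)$ be the probability that the edges of $D$ are open and those of $\partial D$ are closed. Define
\[
Z_p(\lambda)=\sum_{D}\mu_p(D)\,e^{-kT_p(D)},
\]
where the sum runs over all $(\lambda,n)$-incompressible animals containing the origin. The events defining $\mu_p(D)$ are disjoint. Together with Theorem~\ref{thm:core} this gives
\begin{equation}\label{eq:Z}
e^{-C_0n^2}\leq Z_p(\lambda)\leq1,
\end{equation}
where $C_0$ depends only on $p$ and $p'$.

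\subsubsection{Tracks and blueprints}
Let $D$ be a $(K\lambda,n)$-incompressible animal of diameter at most $n^2$ whose highest rightmost vertex is the origin. For $0\leq j\leq k+1$, let $\Gamma_j$ be the boundary of the $\varrho_j$-neighbourhood of the convex hull of $D$, where $\varrho_j=10g(k+j)$. Write $P=P(D)$ for the Euclidean length of $\Gamma_0$. Then $P\geq\max\{n,gk\}$, and every $\Gamma_j$ has length between $P$ and $3P$.

Fix $1\leq j\leq k$ and parametrise $\Gamma=\Gamma_j$ by arc length, starting from $(\varrho_j,0)$. Let $\nu(s)$ be the outer unit normal. We give the point $\Gamma(s)+h\nu(s)$ the coordinates $(s,h)$, for $|h|\leq5g$. The curvature of $\Gamma$ is at most $1/(10gk)$. So, on sets of diameter at most $20g$, this chart is arbitrarily close to an isometry when $n$ is large, uniformly in $D$ and $j$.

A \emph{track} on $\Gamma$ is a sequence of lattice points $x_1,\dots,x_m,x_{m+1}=x_1$ that starts at $x_1=(\varrho_j,0)$ and goes once around $\Gamma$, and whose coordinates $(s_i,h_i)$ satisfy
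\begin{equation}\label{eq:track}
\ell_0\leq\ell_i:=s_{i+1}-s_i\leq g,\qquad|h_i|\leq\sqrt g,\qquad|h_{i+1}-h_i|\leq3\sqrt{\ell_i}.
\end{equation}
These points will be the gates of a ladder. A \emph{blueprint} $\sigma$ consists of an animal $D$ as above and a track on each of $\Gamma_1,\dots,\Gamma_k$. We write $\prod_{\ell\in\sigma}$ for a product over the step lengths $\ell_i$ of all $k$ tracks.

Every track satisfies
\begin{equation}\label{eq:tension}
\sum_{i=1}^m\xi(x_{i+1}-x_i)\leq T_p(\Gamma)+Cm\leq T_p(D)+Cgk+Cm.
\end{equation}
To see this, put $\theta_i=\Gamma'(s_i)$ and $\kappa_i=t_{\theta_i}\cdot\nu(s_i)$. As $n\to\infty$ we have
\[
x_{i+1}-x_i=\ell_i\theta_i+(h_{i+1}-h_i)\nu(s_i)+o(1),
\]
so \eqref{eq:curv} and \eqref{eq:track} give
\[
\xi(x_{i+1}-x_i)\leq\ell_i\,\xi(\theta_i)+(h_{i+1}-h_i)\kappa_i+C.
\]
The first terms add up to $T_p(\Gamma)+o(m)$. The second terms add up to $o(m)$ by summation by parts, because $\kappa_{i+1}-\kappa_i=o(1)$ and $|h_i|\leq\sqrt g$.

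From now on, when a track is given, we subtract from $h$ the piecewise linear interpolation of the values $h_i$. In these straightened coordinates the gates are the points $(s_i,0)$. Distances up to $g$ are distorted by a factor of at most $1.01$, since the slopes involved are at most $3\ell_0^{-1/2}$. Let $\delta(s)$ be the distance from $s$ to the nearest $s_i$.

We also need two curves from $\Gamma_0$ to $\Gamma_{k+1}$, which we call columns. The \emph{eastern column} is the segment from $(\varrho_0,0)$ to $(\varrho_{k+1},0)$. For the \emph{western column}, take the westward horizontal ray from a leftmost vertex of $D$, and on each track choose, by a fixed rule, a gate $x_i$ within distance $2g$ of this ray. Take the segments $\{s_i\}\times[-4g,4g]$ through these gates and join their consecutive ends by straight segments. Extend the first and last of them along the normal to $\Gamma_0$ and $\Gamma_{k+1}$. Both columns have length at most $Cgk$.

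\subsubsection{The event of a blueprint}
Let $E_\sigma$ be the event that the following hold, where (E3)--(E5) are required for every gate of every track.
\begin{enumerate}[(E1)]
\item The edges of $D$ and the edge from $0$ to $(1,0)$ are open. All other edges of $\partial D$ are closed.
\item The horizontal segment from $(1,0)$ to $(\varrho_0,0)$ is open, and so is every edge with both ends within distance $2$ of $\Gamma_0$, $\Gamma_{k+1}$ or a column. An open path as in Lemma~\ref{lem:cigar}(b) joins $(\varrho_{k+1},0)$ to $(2N,0)$.
\item All edges of the box $B_i=x_i+[-100r_0,100r_0]^2$ are open, and so is every edge with both ends within distance $2$ of the segment $\{s_i\}\times[-R,R]$.
\item Let $x_i^\pm$ be lattice points nearest to $(s_i,\pm R)$. For each sign, open paths as in Lemma~\ref{lem:cigar}(b) join both $x_i^\pm$ and $x_{i+1}^\pm$ to a fixed lattice point nearest to $(s_i+\ell_i/2,\pm(R+\ell_i/2))$.
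\item Put $x_i^*=x_i+(\frac12,\frac12)$. There is a dual path from $x_i^*$ to $x_{i+1}^*$ in $\Cig_{r_0}(x_i^*,x_{i+1}^*)$ such that every edge it crosses is closed or belongs to $B_i$ or $B_{i+1}$.
\end{enumerate}
This event depends only on the edges in $[-3N,3N]^2$.

On $E_\sigma$ each track carries a ladder, with rungs given by (E3) and rails given by (E4). The cell $\gamma_i$ has length at most $C\ell_i$. By the shape of the cigars, the rails $\beta_i$ and $\alpha_i$ lie in the regions
\begin{equation}\label{eq:rails}
s_i-5\leq s\leq s_{i+1}+5,\qquad\tfrac12(R+\delta(s))\leq\pm h\leq2(R+\delta(s)),
\end{equation}
and in particular in the band $|h|\leq2g$. The edges on which (E5) depends lie in the region
\begin{equation}\label{eq:diamond}
s_i<s<s_{i+1},\qquad\delta(s)\geq50r_0,\qquad|h|\leq\delta(s)/4.
\end{equation}
So the conditions (E5) depend on pairwise disjoint sets of edges, and none of these edges is involved in (E1)--(E4).

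\begin{lemma}\label{lem:lower}
For suitable constants $c$ and $C$, the weights
\[
\fp(\sigma)=\mu_p(D)\,e^{-kT_p(D)}\,e^{-C(P+gk^2)}\prod_{\ell\in\sigma}c\,\ell^{-1/2}
\]
satisfy $\Prob_p(\bigcup_{\sigma\in\cS}E_\sigma)\geq\sum_{\sigma\in\cS}\fp(\sigma)$ for every set $\cS$ of blueprints.
\end{lemma}

\begin{proof}
Let $m(\sigma)$ be the total number of gates. Condition (E1) has probability at least $\mu_p(D)$ and is independent of the others. Conditions (E2)--(E4) are increasing, so by Lemma~\ref{lem:cigar}(b) and the Harris inequality they hold with probability at least $e^{-CP}c^{m(\sigma)}$. Each condition (E5) holds independently, with probability at least $c\,\ell_i^{-1/2}e^{-\xi(x_{i+1}-x_i)}$ by Lemma~\ref{lem:cigar}(a) and Theorem~\ref{thm:OZ}. With \eqref{eq:tension} we obtain a lower bound for $\Prob_p(E_\sigma)$ of the form $\fp(\sigma)$.

It remains to control overlaps. Fix a configuration $\omega$ and consider the blueprints with $\omega\in E_\sigma$. They all have the same animal $D$, by (E1), and hence the same curves $\Gamma_j$ and coordinates $s$. We claim that, given a gate $x_i$, there are at most $C_1$ possibilities for $x_{i+1}$, where $C_1$ does not depend on $g$.

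The path in (E5) contains a closed dual path from the boundary of $B_i$ to the boundary of $B_{i+1}$. By \eqref{eq:rails} and \eqref{eq:diamond}, the open walk $\gamma_i$ winds once around this path, and hence around its whole closed dual cluster. That cluster is therefore contained in
\[
\{s_i-5\leq s\leq s_{i+1}+5,\ |h|\leq2(R+\delta(s))\}.
\]
Since it reaches $B_{i+1}$, any of its vertices with largest $s$-coordinate is within $10R$ of $x_{i+1}$. At most $C$ closed dual clusters touch $B_i$, and the claim follows.

The claim gives $\sum_{\sigma:\,\omega\in E_\sigma}(2C_1)^{-m(\sigma)}\leq1$. Taking expectations,
\[
\Prob_p\Big(\bigcup_{\sigma\in\cS}E_\sigma\Big)\geq\sum_{\sigma\in\cS}(2C_1)^{-m(\sigma)}\,\Prob_p(E_\sigma),
\]
and we absorb the extra factor into $c$.
\end{proof}

\subsection{Images of the patterns}
Let $A$ be a constant depending only on $p,p',K$, to be fixed in the next lemma. Given a blueprint $\sigma$ and $y\in\Z^2$, let $E'_\sigma(y)$ be the event that there exist an animal $D'\ni y$ and, for each track of $\sigma$, lattice points $y_1,\dots,y_m,y_{m+1}=y_1$ with the following properties.
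\begin{enumerate}[(F1)]
\item The animal $D'$ is $(\lambda,n)$-incompressible, its edges are open, and all edges of $\partial D'$ at Euclidean distance more than $A$ from $y$ are closed.
\item For each track, $|y_{i+1}-y_i|\leq A\ell_i$ for all $i$, and $D'$ lies within distance $Ag$ of the convex hull of the points $y_i$.
\item For each track and each $i$, a closed dual path joins the discs of radius $A$ about $y_i$ and $y_{i+1}$. All these paths are disjoint, and none of them crosses an edge with an end in $D'$.
\end{enumerate}

Let $H$ be the event that $[-2N,2N]^2\setminus[-N,N]^2$ contains an open circuit around the origin which is joined to infinity by an open path outside $[-N,N]^2$. If $H$ fails, then a closed dual path crosses this annulus or a closed dual circuit surrounds $[-N,N]^2$. Hence, by Theorem~\ref{thm:OZ},
\begin{equation}\label{eq:H}
\Prob_p(H)\geq1-Ce^{-cN}.
\end{equation}

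\begin{lemma}\label{lem:image}
The following holds if $A$ is large enough. Let $\omega\in E_\sigma\cap H$ and let $G$ be the open cluster of the origin, which is infinite. If $f$ is a $K$-quasi-isometry from $G$ to an open cluster $G'$ of a configuration $\omega'$, then $\omega'\in E'_\sigma(f(0))$.
\end{lemma}

\begin{proof}
The path to $(2N,0)$ in (E2) meets the circuit given by $H$. So there is an open \emph{exit path} from $(\varrho_{k+1},0)$ to infinity that keeps Euclidean distance more than $\Lambda$ from all ladders. Let $u=0$. Choose $v$ so far along the exit path that $f(v)$ lies outside the convex hull of the images of all cells.

We check that the $k$ ladders are admissible. Since $d_G$ dominates the Euclidean distance, it is enough to separate sets in the plane.

For (L1), concatenate the dual paths in (E5) along one track, and let $I$ be the set of vertices of $G$ around which this closed dual walk winds an odd number of times. The walk goes once around $D$. It avoids the outward normal ray from $x_i^+$ and the inward normal segment from $x_i^-$ to the convex hull of $D$. Thus $x_i^-\in I$ and $x_i^+\notin I$. An open edge with exactly one end in $I$ is crossed by the walk, so it lies in some box $B_i$. This box is fully open, and so both ends are within graph distance $r$ of $x_i$.

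Property (L2) follows from \eqref{eq:rails} and $\ell_i\geq\ell_0$. For (L4), follow the horizontal axis from $x_1$ eastwards to the exit path, and westwards to the origin.

For (L3), fix a cell $\gamma_i$. At least one of the two columns passes through a gate of its ladder other than $x_i$ and $x_{i+1}$, and that column is far from $\gamma_i$. The other ladders, the open walks along $\Gamma_0$ and $\Gamma_{k+1}$, the segment from $0$ to $\Gamma_0$ and the exit path are also far from $\gamma_i$. Together with the column they form a connected set containing $u$ and $v$. The gates $x_{i+2},\dots,x_{i-1}$ are joined to the column by their rungs and the rails $\beta_{i+2},\dots,\beta_{i-2}$. These are far from $\gamma_i$ by \eqref{eq:rails}.

We may therefore apply Lemma~\ref{lem:ladder}. Let $D'$ be the subgraph of $G'$ induced by $S(D)$, and put $y=f(0)$ and $y_i=f(x_i)$. Absent edges are closed in $\omega'$, and $D$ is far from all cells. So parts (a) and (b) of the lemma give (F3).

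The cell $\gamma_i$ has length at most $C\ell_i$. Hence $y_{i+1}$ and all of $f\beta_i$ lie within $KC\ell_i$ of $y_i$. Since $w_{f\beta}(f(v))=0$, part (c) and \eqref{eq:const} show that $w_{f\beta}=1$ on $D'$. Thus $D'$ lies in the convex hull of $f\beta$, which gives (F2).

By (E1), the animal $D$ is attached to the rest of $G$ by a single edge at the origin, so $d_D=d_G$ on $D$. Moreover $d_{D'}\geq d_{G'}$ on $D'$, and $D'$ contains the image paths of the edges of $D$. Hence $f\colon D\to D'$ is a $K$-embedding, and $D'$ is $(\lambda,n)$-incompressible by \eqref{eq:inherit}. Finally, an open edge of $\partial D'$ has an end $z\notin S(D)$ with $d_{G'}(z,f(x))\leq F+1$ for some $x\in D$. Choose $x'\in G$ with $d_{G'}(z,f(x'))\leq K$. Then $x'\notin D$ and $d_G(x,x')\leq C$. Every path from $x$ to $x'$ passes through the origin, so $d_G(x,0)\leq C$ and $|z-y|\leq C$. This gives (F1).
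\end{proof}

The next proof uses a skeleton argument of the kind familiar from the Wulff construction~\cite{ACC}.

\begin{lemma}\label{lem:upper}
For suitable constants $C,C_g\geq1$ and every $y\in\Z^2$,
\[
\Prob_{p'}(E'_\sigma(y))\leq\fq(\sigma):=C_g^{\,k}\,Z_{p'}(\lambda)\prod_{\ell\in\sigma}C\ell.
\]
\end{lemma}

\begin{proof}
In this proof $\tau$ and $\xi$ refer to $p'$. Fix an incompressible animal $D'\ni y$. Condition (F1) has probability at most $C\mu_{p'}(D')$ and is independent of (F3). By Theorem~\ref{thm:OZ}, the discs about $y_i$ and $y_{i+1}$ are joined by a closed dual path with probability at most $C\tau(y_{i+1}-y_i)$. By the BK inequality and a sum over $D'$, it is enough to show for each track that
\begin{equation}\label{eq:onering}
\sum_{(y_i)}\ \prod_{i=1}^m\tau(y_{i+1}-y_i)\leq C_g\,e^{-T_{p'}(D')}\prod_{i=1}^mC\ell_i,
\end{equation}
where the sum runs over the closed polygons satisfying (F2).

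Split the steps into $\lceil m/g\rceil$ blocks of at most $g$ consecutive steps. Call the polygon through the endpoints of the blocks the skeleton. There are at most $C_gm^2$ choices of $y_1$ and at most $(3Ag^2)^2$ choices for the displacement of each block. Since $(3Ag^2)^{2/g}\leq C$, there are at most $C_gC^m$ skeletons. The animal $D'$ lies within $2Ag^2$ of the convex hull of the skeleton. So the skeleton has $\xi$-length at least $T_{p'}(D')-C_g$.

Consider a block with displacement $z$, and let $\theta$ be the direction of $z$, chosen arbitrarily if $z=0$. Summing over its steps $z_i$, which satisfy $|z_i|\leq A\ell_i$ and $\sum z_i=z$, we obtain from \eqref{eq:linear} that
\[
\sum\prod_i\tau(z_i)=e^{-\xi(z)}\sum\prod_i\tau(z_i)e^{t_\theta\cdot z_i}\leq e^{-\xi(z)}\prod_iC\ell_i.
\]
Multiplying over blocks and summing over skeletons gives \eqref{eq:onering}.
\end{proof}

We now compare the two estimates. The gain comes from the many scales available for each step of a track.

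\begin{lemma}\label{lem:sum}
There are $g$, $\eta$ and $\eps>0$, depending only on $p,p',K$, such that for every $\lambda\geq2$ and all sufficiently large $n$,
\[
\sum_\sigma\frac{\fp(\sigma)}{\fq(\sigma)}\geq e^{\eps n^2}\,\frac{Z_p(K\lambda)}{Z_{p'}(\lambda)}.
\]
\end{lemma}

\begin{proof}
A step of length $\ell$ contributes a factor $c_1\ell^{-3/2}$ to $\fp(\sigma)/\fq(\sigma)$, where $c_1>0$ does not depend on $g$. Fix $g\geq8\ell_0$ so large that
\[
\frac{c_1}{6}\left\lfloor\log_2\frac{g}{2\ell_0}\right\rfloor\geq e.
\]
Given $D$, build a track on $\Gamma_j$ step by step, in the coordinates of \eqref{eq:track}. While the remaining arc length exceeds $g$, take any step allowed by \eqref{eq:track} with $\ell\leq g/2$. For $\ell_0\leq L\leq g/4$, the allowed steps with $L\leq\ell<2L$ include all lattice points of a coordinate rectangle with sides $L$ and $\sqrt L$. There are at least $L^{3/2}/2$ of them, and their factors add up to at least $c_1/6$. Summing over dyadic ranges, the factors of all allowed steps add up to at least $e$.

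Eventually the remaining arc length lies in $(g/2,g]$. We then close the track with one step, which \eqref{eq:track} allows because $2\sqrt g\leq3\sqrt{g/2}$. Induction on the remaining length gives
\[
\sum_{\text{tracks on }\Gamma_j}\ \prod_ic_1\ell_i^{-3/2}\geq c_1g^{-3/2}\,e^{P/g-1}.
\]
Therefore
\[
\sum_\sigma\frac{\fp(\sigma)}{\fq(\sigma)}\geq\frac1{Z_{p'}(\lambda)}\sum_D\mu_p(D)e^{-kT_p(D)}\exp\left(\frac{kP}{g}-CP-Cgk^2-C_gk\right),
\]
where $D$ runs over the animals allowed in a blueprint. Fix $\eta$ so small that $Cg\eta\leq1/(4g)$. Since $P\geq n$ and $k\to\infty$, the last exponential is at least $e^{kn/(2g)}$ for large $n$.

Animals of diameter more than $n^2$ contribute at most $e^{-ckn^2}$ to $Z_p(K\lambda)$, which is less than half of it by \eqref{eq:Z}. Each of the other animals has at most $(n^2+1)^2$ translates containing the origin, and one of them is allowed in a blueprint. Thus
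\[
\sum_D\mu_p(D)e^{-kT_p(D)}\geq\frac{Z_p(K\lambda)}{2(n^2+1)^2},
\]
and the lemma holds with $\eps=\eta/(3g)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: separating the thresholds}
As $K$ is an arbitrary integer, it is enough to show that almost surely there do not exist $K$-quasi-isometries in both directions between $\cC$ and $\cC'$.

Fix an integer $J\geq2C_0/\eps$. Put $p_i=p$ for even $i$ and $p_i=p'$ for odd $i$. For large $n$, the bounds \eqref{eq:Z} apply to all of $Z_{p_i}(K^i)$, $1\leq i\leq J+1$. Hence there is an index $i=i(n)\leq J$ with
\[
\frac{Z_{p_{i+1}}(K^{i+1})}{Z_{p_i}(K^i)}\geq e^{-C_0n^2/J}\geq e^{-\eps n^2/2}.
\]
This is where we use that neither $C_0$ nor $\eps$ depends on $\lambda$. If $i$ is odd, call the first configuration the \emph{source} and the second the \emph{target}. If $i$ is even, reverse these roles. We apply the preceding lemmas with $\lambda=K^i$, with the parameter of the source in place of $p$ and that of the target in place of $p'$. Lemma~\ref{lem:sum} gives
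\[
\sum_\sigma\frac{\fp(\sigma)}{\fq(\sigma)}\geq e^{\eps n^2/2}.
\]

A blueprint has at most $Cn^3$ gates, so $e^{-C_0n^2}\leq\fq(\sigma)\leq e^{n^4}$ for large $n$. Sort the blueprints by the integer part of $\log\fq(\sigma)$. By Lemma~\ref{lem:lower} we find a number $q\geq e^{-C_0n^2-1}$ and a set $\cS$ of blueprints such that
\begin{equation}\label{eq:gap}
\fq(\sigma)\leq eq\quad\text{for all }\sigma\in\cS,\qquad\text{and}\qquad\Prob\Big(\bigcup_{\sigma\in\cS}E_\sigma\Big)\geq n^{-5}e^{\eps n^2/2}q
\end{equation}
in the source. We choose a radius between the two corresponding thresholds,
\[
L_n=q^{-1/2}e^{-\eps n^2/8}.
\]
The probability in \eqref{eq:gap} is at most one, and so $n^{-5}e^{\eps n^2/4}\leq L_n^2\leq e^{C_0n^2+1}$.

The disc of radius $L_n$ about the origin contains at least $cL_n^2/N^2$ disjoint lattice translates of $[-3N,3N]^2$. By independence and \eqref{eq:gap}, the probability that in the source none of them carries a translate of an event $E_\sigma$ with $\sigma\in\cS$ is at most
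\[
\exp\big(-cn^{-11}e^{\eps n^2/4}\big).
\]
By \eqref{eq:H}, the probability that the translate of $H$ fails for one of them is at most $CL_n^2e^{-cn^3}$. Outside these two events, select a centre $u_n$ and a blueprint $\sigma_n\in\cS$ such that $E_{\sigma_n}\cap H$ occurs at $u_n$, by a rule that depends only on the source. The target is independent of this choice. By Lemma~\ref{lem:upper} and \eqref{eq:gap}, the probability that it belongs to $E'_{\sigma_n}(y)$ for some $|y|\leq nL_n$ is at most
\[
Cn^2L_n^2\,q=Cn^2e^{-\eps n^2/4}.
\]

All three bounds are summable in $n$. By the Borel--Cantelli lemma and Lemma~\ref{lem:image}, the following holds almost surely for all large $n$. The vertex $u_n$ belongs to the infinite cluster of the source, $|u_n|\leq L_n$, and every $K$-quasi-isometry $f$ from this cluster to the infinite cluster of the target satisfies
\begin{equation}\label{eq:escape}
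|f(u_n)|>nL_n.
\end{equation}

On the other hand, Theorem~\ref{thm:AP} and the Borel--Cantelli lemma show that, almost surely, for every vertex $o$ of either infinite cluster the ratio $d(o,x)/|x-o|$ is bounded over all $x\neq o$ in that cluster. If $f$ is a $K$-quasi-isometry in either direction, then $|f(x)-f(o)|\leq Kd(o,x)$, and so $|f(x)|/(1+|x|)$ is bounded. If such maps existed in both directions, one of them would go from the source to the target for infinitely many $n$, contradicting \eqref{eq:escape}. \qed

\end{document}
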